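\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}} \newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}} \newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon} \newcommand{\ls}{\lesssim}
\newcommand{\cN}{\mathcal{N}} \newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}} \newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}} \newcommand{\fA}{\mathfrak{A}}
\newcommand{\sU}{\mathsf{U}} \newcommand{\sW}{\mathsf{W}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain} \newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark} \newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Small data blow-up on almost every torus]%
{Small data blow-up in critical $H^s(\T^n)$ spaces for the nonlinear Schr\"odinger equation on almost every rectangular torus}
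\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that small solutions of the focusing quintic Schr\"odinger equation on a typical torus need not be global. On Lebesgue almost every rectangular torus of large dimension $n$, there are smooth solutions which blow up in finite time and whose data are arbitrarily small in $H^s$ for all $s<n-C_0$, where $C_0$ is an absolute constant. This range contains the critical index $(n-1)/2$. The blow-up time is bounded by a power of the inverse size of the data.
\end{abstract}
\maketitle

\section{Introduction and main result}\label{intro}

\noindent
This paper concerns the Cauchy problem
\begin{equation}\label{nls}
\begin{cases}
iu_t+\Delta_\theta u=\pm|u|^{2k}u\\
u(0,x)=\phi(x),
\end{cases}
\qquad (t,x)\in\R\times\T^n,
\end{equation}
where $k\in\N$, $\T^n=\R^n/(2\pi\Z)^n$ and $\Delta_\theta=\sum_j\theta_j\partial_j^2$ with $\theta\in(0,\infty)^n$. After a dilation of each variable, this is the equation on the rectangular torus with sides $2\pi\theta_j^{-1/2}$. The lower sign is the focusing one. Scaling singles out the critical index
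\[
s_{n,k}=\frac n2-\frac1k .
\]
On $\R^n$, Cazenave and Weissler \cite{CW} proved two things at this regularity: the problem is locally well-posed, and small data give global solutions. The first has been carried over to tori, starting from the subcritical theory of Bourgain \cite{B93} and the energy critical theorem of Herr, Tataru and Tzvetkov \cite{HTT}. We quote the case relevant here.

\begin{theorem}[Wang \cite{Wang} for the square torus; Guo, Oh and Wang \cite{GOW}]\label{known}
Let $n\ge4$ and $k\ge2$. For every $\theta$, \eqref{nls} is locally well-posed in $H^s(\T^n)$ for $s\ge s_{n,k}$.
\end{theorem}

\begin{remark}
Global existence for small data is obtained in \cite{B93,HTT,Wang} only when $s_{n,k}\le1$ and the data are small in $H^1$. See \cite{IP,Kwak} for large data in the energy critical case. Waves on a torus do not decay, so these results rest on conservation of mass and energy. When $s_{n,k}>1$ the conservation laws do not control the critical norm, and it is a natural question whether small solutions are global at all.
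\end{remark}

\begin{remark}
The classical blow-up solutions \cite{Gl,Ka}, and the defocusing ones in \cite{MRRS,OAI}, have data which are not small in the critical space. Small data blow-up is known for certain quadratic systems \cite{OS}. For \eqref{nls}, small solutions can develop large Sobolev norms \cite{CKSTT,GK,HP,Chen}, but these results concern equations with global solutions. On irrational tori resonances are scarce, and one expects more stability \cite{SW,BC}. The growth obtained there in \cite{GG} uses rational approximations of the torus.
\end{remark}

Our main result answers the question in the negative for the focusing quintic equation
\begin{equation}\label{quintic}
iu_t+\Delta_\theta u=-|u|^4u,\qquad s_{n,2}=\frac{n-1}2 .
\end{equation}

\begin{theorem}[Main result]\label{main}
There are absolute constants $n_0$ and $C_0$ with the following property. Let $n\ge n_0$. For Lebesgue almost every $\theta\in(0,\infty)^n$ there are trigonometric polynomials $\phi_N$, indexed by a sequence $N\to\infty$, such that
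\begin{itemize}
\item $\|\phi_N\|_{H^s(\T^n)}\ls_s N^{(s-n+C_0)/2}$ for every $s\ge0$;
\item the smooth solution of \eqref{quintic} with $u(0)=\phi_N$ blows up before the time $N^{2n}$.
\end{itemize}
In particular, for every $s<n-C_0$, every neighborhood of zero in $H^s(\T^n)$ contains smooth data which blow up in finite time.
\end{theorem}

\begin{remark}
We may take $n_0\ge20C_0$. The range of $s$ then contains the critical index, and also indices above $n/2$, where $H^s$ is an algebra. By persistence of regularity, the solutions of Theorem \ref{known} have the same lifespan as the smooth ones. So the small data theorem of Cazenave and Weissler fails on these tori. In terms of $\eta=\|\phi_N\|_{H^{(n-1)/2}}$, the lifespan is at most $\eta^{-9}$. Thus almost global existence fails as well.
\end{remark}

\begin{remark}
The torus is fixed in advance and is typical in the sense of measure. It is Diophantine, and no near-resonance of its side lengths is used. We work only with the resonances common to all rectangular tori. The proof does not cover the square torus, the defocusing sign, low dimensions, or $s\ge n-C_0$.
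\end{remark}

\begin{remark}
The solution is the sum of a \emph{pump}, a much smaller \emph{probe}, and an error. Both start at frequencies of order $N^{1/2}$. The pump is a periodic orbit of the resonant system, up to phase rotations. We design it so that its six-wave interactions act on the probe as the potential $\sum_j\cos mx_j$. This potential is a lens. It raises the frequency of the probe to about $N$, and turns it into a wave which focuses at scale $N^{-1}$. The process takes a time $N^{2n-C}$. On a typical torus such a wave needs a time of about $N^{2n-2}$ to refocus, as observed by Deng, Germain and Guth \cite{DGG}. So the probe stays linear until it focuses for the first time, and then a virial inequality forces blow-up. The pump may be unstable. We use its reversibility to solve the linearized equation with polynomial bounds, by adjusting the data at low frequencies.

Several ingredients are borrowed. Raising frequencies with a time dependent potential goes back to Bourgain \cite{B99}. The reduction around one large mode is as in \cite{FGL}, and the averaging is as in \cite{Bam}. The multilinear estimates use the spaces and the cube decomposition of \cite{HTT,Wang}. The blow-up criterion combines the virial identities of Glassey \cite{Gl} and Kavian \cite{Ka} with an argument in the spirit of Lushnikov \cite{Lu}.
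\end{remark}

Section \ref{pre} fixes notation and function spaces. Section \ref{str} contains two long time Strichartz estimates. In Section \ref{res} we construct the pump and the probe. In Section \ref{non} we prove the nonlinear estimates and Theorem \ref{main}.

\section{Preliminaries}\label{pre}

\noindent
Measures on tori are normalized, and $\|\cdot\|$ is the $L^2$ norm. The $\ell^p$ norm of a function is that of its Fourier coefficients, and its \emph{spectrum} is their support. We write $|\xi|=\max_j|\xi_j|$, and $\Pi_E$ for the Fourier projection to $E\subset\Z^n$. Put $d=n-1$. We assume
\begin{equation}\label{dioph}
|\kappa\cdot\theta|\gtrsim|\kappa|^{-n}\qquad\text{for all }\kappa\in\Z^n\setminus\{0\},
\end{equation}
which holds for almost every $\theta$.

\subsection*{The parameters}
Let $q=47$, and let $P$ be a large odd integer prime to $q$. Set
\begin{gather*}
K=\lceil P^{1+1/n}\rceil,\qquad N=2K^2,\qquad \delta=N^{-C_1},\qquad \rho=\delta^{C_2},\\
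\mu=N^{3-n/2},\qquad \eps=\mu/\rho .
\end{gather*}
The pump will have size $\eps$ and the probe size $\mu$. The absolute constants $C_1$, $C_2$, $n_0$ are chosen large in this order, and then $P\to\infty$. Constants in $\ls$ may depend on $n,\theta,C_1,C_2$, but not on $P$. \emph{An exponent denoted by $C$ is independent of $n$, $C_1$ and $C_2$.} We write $A\preceq B$ if $A\le N^CB$ for large $P$. A quantity is \emph{negligible} if it is $O(N^{-l})$ for every $l$. We also put
\begin{gather*}
m=16q^2,\qquad \gamma=\frac{P^3}{20m^2},\qquad s_*=\frac1{2\gamma m^2},\\
c_*=12\Big(\frac32\Big)^{d-1},\qquad T_1=\frac{\gamma}{c_*\delta^4},\\
t_1=N^{-5/4},\qquad T=t_1+\eps^{-4}T_1,\qquad I=[-T,-t_1].
\end{gather*}
Note that $1\le T_1\le\delta^{-5}N^{-20}$ and $\rho^4N^{2n-12}\le|I|\le N^{2n-1}$.

\subsection*{The resonant system}
For $\tau\in\T^n$ let $S(\tau)=\exp(i\sum_j\tau_j\partial_j^2)$, and define
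\[
\cN_\tau(f)=S(-\tau)\big(|S(\tau)f|^4S(\tau)f\big),\qquad \cN(f)=\int_{\T^n}\cN_\tau(f)\,d\tau .
\]
With $\tau(t)=t\theta+(s_*,\dots,s_*)$, the function $u=S(\tau(t))a$ solves \eqref{quintic} if and only if
\begin{equation}\label{int}
\dot a=i\cN_{\tau(t)}(a).
\end{equation}
The \emph{resonant system} is $\dot f=i\cN(f)$. It does not depend on $\theta$. It keeps the interactions for which the signed sums of the frequencies and of their squares vanish in every coordinate. Its Hamiltonian is $H(f)=\frac13\iint|S(\tau)f|^6dx\,d\tau$.

The derivative of $\cN_\tau$ at $U$ is $D\cN_\tau(U)=\cA_\tau+\cB_\tau$, where, with $U_\tau=S(\tau)U$,
\[
\cA_\tau v=3S(-\tau)\big(|U_\tau|^4S(\tau)v\big),\qquad
\cB_\tau v=2S(-\tau)\big(|U_\tau|^2U_\tau^2\,\overline{S(\tau)v}\big).
\]
Both have norm $\ls\|U\|_{\ell^1}^4$ on $L^2$, and $\cA_\tau$ is self-adjoint. Let $\cA,\cB$ be their averages in $\tau$. Each term of $|U_\tau|^4$ is a multiple of $\prod_je^{i(h_jx_j-\sigma_j\tau_j)}$. In $\cA$ it moves the frequency $\xi$ to $\xi+h$, and it does so exactly when
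\begin{equation}\label{hop}
h_j(2\xi_j+h_j)=\sigma_j\qquad\text{for all }j.
\end{equation}

\begin{lemma}\label{range}
Let $U$ have spectrum in $|\xi|\le K$. Then $D\cN(U)$ commutes with every real multiplier which is a function of $\max(|\xi|,N)$, and $\cB$ only involves frequencies $|\xi|\le2K$. If $U$ is independent of $x_n$, then $\cA$ preserves $\xi_n$, and $\cB$ only involves frequencies with $\xi_n=0$.
\end{lemma}
\begin{proof}
In \eqref{hop} we have $|h_j|\le4K$ and $|\sigma_j|\le2K^2$. So $h_j\ne0$ implies that $|\xi_j|$ and $|\xi_j+h_j|$ are at most $N$. If $\cB$ couples $\xi$ and $\xi'$, then $\xi_j^2+\xi_j'^2\le3K^2$. This sum vanishes for $j=n$ if $U$ is independent of $x_n$.
\end{proof}

\subsection*{The function spaces}
For a right continuous scalar function $g$ on $I$, let $\|g\|_{V^2}$ be the sum of $\sup|g|$ and the $2$-variation of $g$. For a weight $w>0$ on $\Z^n$ put
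\[
\|r\|_{Y_w}=\Big(\sum_\xi w(\xi)^2\|\widehat r(\xi)\|_{V^2}^2\Big)^{1/2}.
\]
These are the spaces $Y^s$ of \cite{HTT}, with the linear flow removed. We use two standard facts, see \cite[Section 2]{HHK} and \cite[Section 2]{HTT}. The first is the duality estimate
\begin{equation}\label{dual}
\Big\|\int_{-T}^tf\Big\|_{Y_w}\ls\sup_{\|v\|_{Y_{1/w}}\le1}\Big|\int_I\langle f,v\rangle\,dt\Big| .
\end{equation}
The second is the embedding $Y_1\subset U^6(L^2)$, by which an $L^6$ bound for free solutions extends to $Y_1$. Directly from the definition, if $r(-T)=0$ then
\begin{equation}\label{elem}
\|r\|_{Y_w}\ls\|\dot r\|_{L^1\ell^2_w},\qquad
\|r\|_{Y_1}^2\ls\|\widehat r\,\|_{\ell^2_\xi L^\infty_t}\|\dot r\|_{L^1L^2}.
\end{equation}
Our main space $Y$ consists of the functions in $Y_w$ which are continuous in time, where
\[
w(\xi)=\min\big\{\max(1,|\xi|/N),N^{1/10}\big\}^{120C_1n}\max(1,\delta^6|\xi|)^{2n}.
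\]
This weight is increasing and doubling in $|\xi|$. It equals $1$ for $|\xi|\le N$, it is constant for $N^{11/10}\le|\xi|\le\delta^{-6}$, and $w(\xi)\ge(|\xi|/N)^{2n}$.

\section{Strichartz estimates}\label{str}

\noindent
We measure space-time norms by the averages
\[
[r]_p=\Big(\frac1{|I|}\int_I\|S(\tau(t))r(t)\|_{L^p}^p\,dt\Big)^{1/p}.
\]
Bourgain \cite{B93} proved that $\|e^{it\partial^2}f\|_{L^6(\T^2)}\ls_\eta L^\eta\|f\|$ for every $\eta>0$, if $f$ has spectrum in $[-L,L]$. Applying this in each variable, with Minkowski's inequality, gives
\begin{equation}\label{tensor}
\iint|S(\tau)f|^6dx\,d\tau\ls L\|f\|^6\qquad\text{if $f$ has spectrum in $|\xi|\le L$}.
\end{equation}
The first estimate below is a crude form of the long time estimate in \cite{DGG}.

\begin{lemma}\label{long}
For every cube $E\subset\Z^n$ of side $L\ge N$,
\[
[\Pi_Er]_6\ls N^3\rho^{-2/3}(L/N)^{n/2}\|\Pi_Er\|_{Y_1}.
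\]
\end{lemma}
\begin{proof}
It suffices to treat a constant function $r=f$ and, by Galilean invariance, a cube centered at the origin. The function $G(\tau)=\|S(\tau)f\|_{L^6}^6$ is a nonnegative trigonometric polynomial of degree $O(L^2)$. By \eqref{dioph}, the nonzero frequencies of $G(\tau(t))$ have size $\gtrsim L^{-2n}$. Majorize the indicator of $I$ by a nonnegative function with integral $O(L^{2n})$, whose Fourier transform is supported below these frequencies. Then only the mean of $G$ contributes, and \eqref{tensor} gives $\int_IG(\tau(t))\,dt\ls L^{2n+1}\|f\|^6$. Divide by $|I|\ge\rho^4N^{2n-12}$.
\end{proof}

A function chosen independently of $\theta$ does much better.

\begin{lemma}\label{typical}
For each $P$ let $W\in C(I;L^2)$ be independent of $\theta$, with spectrum in $|\xi|\le N$ and $\|W(t)\|\ls1$. Then for almost every $\theta$ we have $[W]_6\le N$ for all large $P$.
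\end{lemma}
\begin{proof}
Let $\theta$ range over a unit cube. For fixed $t$, the distribution of $\tau(t)$ in $\T^n$ has density $\ls1+|t|^{-n}$. By \eqref{tensor},
\[
\int[W]_6^6\,d\theta\ls\frac N{|I|}\int_I(1+|t|^{-n})\,dt\ls N,
\]
because $t_1^{-n}=N^{5n/4}\le|I|$. So $[W]_6>N$ on a set of measure $O(N^{-5})$. These measures are summable in $P$, and the Borel--Cantelli lemma applies.
\end{proof}

\section{The resonant system}\label{res}

\noindent
From now on all functions are odd in each of $x_1,\dots,x_d$. This class is preserved by all our equations. It has the orthonormal basis
\[
e_\xi=e^{i\xi_nx_n}\prod_{j\le d}\varphi_{\xi_j}(x_j),\qquad \varphi_p(x)=\sqrt2\sin px,\qquad \xi\in\N^d\times\Z .
\]
We first describe the shape of the probe. Fix a nonzero $\chi\in C_c^\infty(-2,-1)$, let $\psi(X)=P^{1/2}\chi(PX)e^{100iKX}$, and put
\begin{gather*}
g_\Gamma(X)=e^{i\Gamma\cos mX}\big(\psi(X)+\psi(-X)\big),\\
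f_\Gamma(x)=\sum_{l\in\Z}(-1)^lg_\Gamma\Big(x-\frac\pi2-\pi l\Big).
\end{gather*}
Then $f_\Gamma$ is an odd function on $\T$ with only odd frequencies, $\|f_\Gamma\|\approx1$, and $\partial_\Gamma f_\Gamma=i\cos(mx)f_\Gamma$.

\begin{lemma}\label{profile}
For $0\le\Gamma\le\gamma$, the part of $f_\Gamma$ outside $50K\le|\xi|\le P^2/4$ is negligible. So is the part of $f_0$ above $200K$. On the line, $b=e^{is_*\partial^2}g_\gamma$ satisfies
\begin{equation}\label{focus}
\|Xb\|\ls N^{-1+2/n},\qquad \|b'\|\ls N .
\end{equation}
For $|s|\ls N^{-5/4}$, the function $e^{is\partial^2}b$ is negligible in $H^1(|X|\ge1)$, with any polynomial weight.
\end{lemma}
\begin{proof}
On the support of $\psi$, the phase $100KX+\Gamma\cos mX$ has derivative $100K+\Gamma m|\sin mX|$. This lies between $100K$ and $100K+P^2/10$. The first two claims follow by integration by parts, each step gaining a factor $P/K$.

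Next, $Xe^{is\partial^2}=e^{is\partial^2}(X-2is\partial)$. Since $\gamma P^{-3}\ls1$, Taylor expansion of the cosine gives $g_\gamma=e^{-iX^2/4s_*}\widetilde g$ with $\|\widetilde g\,'\|\ls K$. Hence $\|Xb\|=2s_*\|\widetilde g\,'\|\ls KP^{-3}\ls N^{-1+2/n}$. Also $\|b'\|=\|g_\gamma'\|\ls P^2$. Finally $\|(X-2is\partial)^lg_\gamma\|\ls_l(P^{-1}+|s|P^2)^l$, and similarly for $g_\gamma'$. This gives the last claim.
\end{proof}

The aim of this section is the following.

\begin{prop}\label{pump}
There are functions $U,W$ on $[0,T_1]\times\T^n$, independent of $\theta$, with these properties.
\begin{itemize}
\item[(i)] $U$ has spectrum in $|\xi|\le K$, and
\[
\|U\|_{\ell^1}+\|\dot U\|_{\ell^1}\ls1,\qquad\|\dot U-i\cN(U)\|\le\rho^3 .
\]
\item[(ii)] For $f$ with spectrum in $|\xi|\le N$, the equation $\dot r=iD\cN(U)r+f$ has a solution with spectrum in $|\xi|\le N$, real linear in $f$, such that $r(0)$ has spectrum in $|\xi|\le K$ and
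\[
\|r\|_{L^\infty L^2}\le\delta^{-C}\|f\|_{L^1L^2}.
\]
\item[(iii)] $W$ solves $\dot W=iD\cN(U)W$, has spectrum in $|\xi|\le N$, and $\|W\|\approx1$. The spectrum of $W(0)$ lies in $|\xi|\le200K$. For some $|\zeta|=1$,
\[
\Big\|W(T_1)-\zeta e^{ix_n}\prod_{j\le d}f_\gamma(x_j)\Big\|\le N^{-40}.
\]
\end{itemize}
\end{prop}

\subsection*{An invariant set of frequencies}
Let $\cR$ be the set of $\xi\in\N^d\times\{0\}$ with $\xi_j\equiv0,\pm1\pmod q$ for all $j\le d$. For $f=\sum_{\xi\in\cR}f_\xi e_\xi$ put $M_j(f)=\sum_{q\mid\xi_j}|f_\xi|^2$.

\begin{lemma}\label{sector}
The resonant system preserves $\ell^2(\cR)$, and there $H$ commutes with $M_1,\dots,M_d$. If $U$ is supported on $\cR$, then $D\cN(U)$ preserves $\ell^2(\cR)$ and its orthogonal complement. On the complement it equals the self-adjoint operator $\cA$.
\end{lemma}
\begin{proof}
Work in one coordinate $j\le d$, with signed frequencies reduced modulo $47$. Let five inputs lie in $\{0,\pm1\}$. The output is congruent to an integer $p$ with $|p|\le5$, and $p^2$ is congruent to the signed sum of the five squares, which lies in $[-2,3]$. So these two integers are equal. Hence $|p|\le1$, and multiples of $q$ occur equally often among the conjugated and unconjugated factors of $H$. This proves the first claim, and shows that $\cA$ preserves $\ell^2(\cR)$.

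Suppose $\cB$ couples $\xi$ and $\xi'$. Then $\xi_n=\xi_n'=0$, and
\[
\xi_j+\xi_j'\equiv\alpha=p_1+p_2+p_3-p_4,\qquad \xi_j^2+\xi_j'^2\equiv\beta=p_1^2+p_2^2+p_3^2-p_4^2
\]
with $p_i\in\{0,\pm1\}$. Thus $(\xi_j-\xi_j')^2\equiv2\beta-\alpha^2$. If $(\beta,|\alpha|)$ is $(0,0)$, $(1,1)$, $(2,0)$ or $(2,2)$, then $\xi_j,\xi_j'\in\{0,\pm1\}$. The other possible values are $(-1,1)$, $(0,2)$, $(1,3)$, $(2,4)$, $(3,1)$, $(3,3)$. They give $2\beta-\alpha^2\in\{-3,-4,-7,-12,5\}$, and none of these is a square modulo $47$. So $\xi,\xi'\in\cR$.
\end{proof}

\subsection*{A normal form}
Let $\fA$ be the space with norm $\sum_\xi e^{|\xi|/P}|f_\xi|$. Call a multilinear map \emph{tame} if it is bounded on $\fA$, and bounded into $\ell^2$ when any one argument is in $\ell^2$ and the others are in $\fA$, uniformly in $P$. Call an analytic map tame if its derivatives are tame on a ball of $\fA$ of fixed radius. By Young's inequality $\cN$ is tame. Tameness is preserved by composition and by local flows. Remainders $O(z^l)$ below are meant in this sense, and for a Hamiltonian they refer to its vector field.

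Let $\one=(1,\dots,1,0)$. Near $e_\one$ we use the symplectic coordinates
\[
f=e^{i\vartheta}\big(\sqrt{M-\|z\|^2}\,e_\one+z\big),\qquad z\in\ell^2(\cR\setminus\{\one\}),
\]
with $M$ close to $1$. Then $H=H_M(z)$, and the resonant system becomes $\dot M=0$, $\dot\vartheta=\partial_MH_M$, $\dot z=i\partial_{\bar z}H_M$. Let $l(\xi)$ be the number of $j\le d$ with $\xi_j\ne1$, and $l_0(\xi)$ the number with $q\mid\xi_j$. We have $\int\varphi_1^6=5/2$, and $\int\varphi_1^4\varphi_p^2=3/2$ for $p\ge3$. Resonance excludes linear terms and terms $z_\xi z_{\xi'}$. So $H_1=H_1(0)+H^{(2)}+O(z^3)$, with
\[
H^{(2)}=\sum_\xi\nu_\xi|z_\xi|^2,\qquad \nu_\xi=\Big(\frac52\Big)^d\Big(3\Big(\frac35\Big)^{l(\xi)}-1\Big).
\]
Call $\xi$ \emph{slow} if $l(\xi)=l_0(\xi)=1$, and \emph{fast} otherwise. A slow frequency is written $[j,p]$: its $j$th coordinate is $p\in q\N$, and it agrees with $\one$ elsewhere. For slow $\xi$ we have $\nu_\xi=\nu:=\frac45(\frac52)^d$.

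\begin{lemma}\label{normal}
Let $R=10C_2$. There is a tame symplectic map $\Psi(z)=z+\Psi_2(z)+O(z^3)$, commuting with the flows of the $M_j$, such that
\[
H_1\circ\Psi=H_1(0)+H^{(2)}+Z+O(z^{R+1}).
\]
Here $Z$ is a polynomial which commutes with the $M_j$ and satisfies $Z(\bar z)=Z(z)$. Moreover:
\begin{itemize}
\item[(a)] No monomial of $Z$ has exactly one fast variable. If a monomial has exactly two, they occur as $z_\xi\bar z_{\xi'}$.
\item[(b)] For slow $z$ we have $Z=G(M_1,\dots,M_d)+Z_0$, where $G$ is a quadratic form and $Z_0=-\kappa_0\sum|z_\xi|^4+O(z^6)$ with $\kappa_0>0$.
\item[(c)] For slow $z$, $\Psi_2(z)$ is a combination of terms $z_{[j,p]}z_{[j',p']}e_\xi$ with $j\ne j'$, where $\xi$ arises from $\one$ by setting $\xi_j=p$, $\xi_{j'}=p'$.
\end{itemize}
\end{lemma}
\begin{proof}
The flow of $H^{(2)}$ is a periodic group of isometries of $\fA$ and of $\ell^2$. So each homological equation is solved by an integral over one period, which preserves tameness. Finitely many Lie transforms give $\Psi$ and a polynomial $Z$ commuting with $H^{(2)}$. The procedure respects the flows of the $M_j$ and the symmetry $H_1(\bar z)=H_1(z)$.

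(a) $Z$ commutes with $\sum\lambda_\xi|z_\xi|^2$, where $\lambda_\xi=\nu_\xi-\nu l_0(\xi)$ vanishes for slow $\xi$. It suffices to show that $\lambda_\xi\ne0$ and $\lambda_\xi+\lambda_{\xi'}\ne0$ for fast $\xi,\xi'$. The rational number $(\frac25)^d\lambda_\xi$ equals $4/5$ if $l(\xi)=1$. Otherwise it has exact denominator $5^{l(\xi)}$. The sum of two such numbers is $8/5$, or has exact denominator $5^{\max(l(\xi),l(\xi'))}$. So it is not zero.

(b), (c) We list the cubic monomials of $H_1$ with at least two slow variables. Since $H_1$ commutes with the $M_j$, up to conjugation they have one of two forms. The first is $z_{[j,p]}z_{[j',p']}\bar z_\xi$ with $j\ne j'$. Resonance forces $\xi$ to be as in (c), and the coefficient does not depend on $p,p'$. The second is $z_{[j,p]}\bar z_{[j,p']}z_\xi$, with $\xi=\one$ outside the $j$th coordinate and $\xi_j\equiv\pm1$. Here resonance gives $\pm\xi_j=h+1$, where $h=\pm p\pm p'$, and $\xi_j^2-1=p'^2-p^2$. Thus $h(h+2)=hh'$ with $h,h'\in q\Z$. So $h=0$ and $\xi=\one$, which is excluded. This proves (c). It also shows that the cubic terms contribute to the slow quartic part of $Z$ only multiples of $M_jM_{j'}$.

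It remains to restrict the quartic part of $H_1$ to slow $z$. The expansion of $\sqrt{1-\|z\|^2}$ gives a multiple of $\|z\|^4$. The rest is $3\iint e_\one^2|S(\tau)z|^4$. Terms involving two directions $j\ne j'$ again give multiples of $M_jM_{j'}$. In a single direction, resonance means $p_1^2+p_3^2=p_2^2+p_4^2$ and $\sum\pm p_i\in\{0,\pm2\}$. The values $\pm2$ are impossible modulo $q$, and so $\{p_1,p_3\}=\{p_2,p_4\}$. Now $\int\varphi_1^2\varphi_p^2\varphi_{p'}^2$ is $1$ for $p\ne p'$ and $3/2$ for $p=p'$. So these terms sum to a positive multiple of $2M_j^2-\frac12\sum_p|z_{[j,p]}|^4$. Terms of odd degree vanish on slow $z$, by commutation with the $M_j$.
\end{proof}

\subsection*{A periodic orbit}
Put $m_A=8q(P+2q)$ and $m_B=8qP$, so that $m_A-m_B=m$. We use two families of pairs of frequencies:
\begin{align*}
A:&\quad(p,\,p+m_A),&&p=2q(2i+1),&&10P\le i<11P;\\
B:&\quad(p',\,p'+m_B),&&p'=4ql,&&9.5P\le l<11.5P .
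\end{align*}
These $3P$ pairs are disjoint. Their union $\mathcal P$ consists of even multiples of $q$ in $[38qP,55qP]$. For one pair from each family,
\begin{equation}\label{digits}
\begin{gathered}
\big((p+m_A)^2-p^2\big)-\big((p'+m_B)^2-p'^2\big)=m(2\xi+m),\\
\xi=(P+2q)(2i+1)-2Pl+m_B .
\end{gathered}
\end{equation}
\emph{Every odd $\xi$ with $|\xi|\le P^2/2$ arises in this way exactly once.} Indeed, $P+2q$ is prime to $P$, so $\xi$ determines $i$ modulo $P$. Then $l=i-\xi/(2P)+O(1)$ lies in the allowed range.

Number the pairs by $\alpha=1,\dots,3P$. Give the lower member of pair $\alpha$ the label $k_p=4(\alpha+7P\alpha^2)$, and the upper member this label plus one. Then $k_p\le N^2$. A relation $k_{p_1}+k_{p_3}=k_{p_2}+k_{p_4}$ forces the two sides to use the same two pairs and the same number of upper members. Put $Q=N^{50}-\frac14$ and $I_p=1+k_p/Q$.

Write a slow solution of $\dot z=i\partial_{\bar z}Z_0$ as $z=\delta e^{-is}\eta(s)$, with $s=2\kappa_0\delta^2t$. Then
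\begin{equation}\label{slow}
\eta_\xi'=i(1-|\eta_\xi|^2)\eta_\xi+\delta^2O(\eta^5).
\end{equation}
Without the last term, this has the $2\pi Q$-periodic solution $\eta^0$ given by
\[
\eta^0_{[j,p]}=\sqrt{I_p}\,e^{-ik_ps/Q}\quad(j\le d,\ p\in\mathcal P),\qquad \eta^0_\xi=0\quad\text{otherwise}.
\]

\begin{lemma}\label{orbit}
Equation \eqref{slow} has a $2\pi Q$-periodic solution with
\[
\|\eta-\eta^0\|_\fA+\|(\eta-\eta^0)'\|_\fA\preceq\delta^2 .
\]
On any interval $[0,s_1]$ with $s_1\le\delta^{-5}$, the linearization at $\eta$ with source $f$ has a solution $v$, real linear in $f$, such that
\[
\|v\|_{L^\infty\ell^2}+\|v(0)\|_\fA\le\delta^{-C}\|f\|_{L^1\ell^2}.
\]
\end{lemma}
\begin{proof}
We have $\|\eta^0\|_\fA\preceq1$. Linearize the unperturbed equation at $\eta^0$. On the support of $\eta^0$, write the perturbation as $e^{-ik_ps/Q}(a+ib)$. Then $a'=0$ and $b'=-2I_pa$. Elsewhere the perturbation is multiplied by $e^{is}$. So over one period the propagator is $\preceq1$ on $\fA$ and on $\ell^2$. By Duhamel's formula, if $\|\eta(0)-\eta^0(0)\|_\fA\le N^{-C}$, then over one period the solution and its linearization differ from the unperturbed ones by $\preceq\delta^2+\|\eta(0)-\eta^0(0)\|_\fA$.

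Since $Z_0(\bar z)=Z_0(z)$, the function $\bar\eta(-s)$ solves \eqref{slow} whenever $\eta$ does. So a solution which is real at $s=0$ and at $s=\pi Q$ is $2\pi Q$-periodic. Consider the map $\eta(0)\mapsto\operatorname{Im}\eta(\pi Q)$ on real data. In the unperturbed case it vanishes at $\eta^0(0)$. Its derivative there is diagonal, with entries $\pm2\pi QI_p$ and $\sin\pi Q=\pm2^{-1/2}$. The contraction principle now gives the periodic solution.

Let $\cM$ be its monodromy, written in real and imaginary parts. It is symplectic, and complex conjugation transforms it into $\cM^{-1}$. Comparing the two resulting formulas for $\cM^{-1}$, and using $\cM\cM^{-1}=1$, gives
\[
\cM=\begin{pmatrix}\mathsf a&\mathsf b\\ \mathsf c&\mathsf a^T\end{pmatrix},\qquad \mathsf c=\mathsf c^T,\qquad \mathsf c\,\mathsf a=\mathsf a^T\mathsf c .
\]
Up to an error $\preceq\delta^2$, the block $\mathsf c$ is diagonal with entries $-4\pi QI_p$ and $\sin2\pi Q=-1$. So $\mathsf c$ is negative definite. Therefore
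\[
\Lambda=\tfrac12(\cM+\cM^{-1})=\operatorname{diag}(\mathsf a,\mathsf a^T)
\]
is self-adjoint for the inner product defined by $\operatorname{diag}(-\mathsf c,-\mathsf c^{-1})$. This inner product is equivalent to the usual one up to a factor $N^C$. Let $\Pi_0$ be the coordinate projection on the support of $\eta^0$. Since $\cos2\pi Q=0$, we have $\|\Lambda-\Pi_0\|\preceq\delta^2$, both on $\ell^2$ and on $\fA$. So the spectrum of $\Lambda$ lies near $\{0,1\}$, and the Riesz projection $\Pi$ for the part near $1$ is close to $\Pi_0$ on both spaces. Hence $\Pi$ maps the range of $\Pi_0$ isomorphically onto its own range, and there $\|\cdot\|_\fA\preceq\|\cdot\|_{\ell^2}$.

Sampling at multiples of the period reduces the inhomogeneous problem to $v_{l+1}=\cM v_l+f_l$ for $0\le l<J$, with $J\le\delta^{-5}$. This is solved by $v_l=y_{l+1}-\cM^{-1}y_l$, provided
\[
y_{l+2}-2\Lambda y_{l+1}+y_l=f_l .
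\]
By the spectral theorem we may treat $\Lambda$ as a real number. If $|\Lambda|\le1$, solve forward with $y_0=y_1=0$. The Green function is bounded by $J$. If $\Lambda>1$, the difference operator is $(\mathsf s-\varrho)(\mathsf s-\varrho^{-1})$, where $\mathsf s$ is the shift and $\varrho>1$. Invert the first factor backward from $l=J$, and the second forward from $l=0$. The Green function is again $O(J)$. Thus $\sup_l\|v_l\|\preceq J^2\sum_l\|f_l\|$. Finally $y_0$ and $y_1$ lie in the range of $\Pi$, which gives the bound for $v_0$ in $\fA$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pump}(i), (ii)]
By Lemma \ref{normal}(a), the flow of $H^{(2)}+Z$ preserves the slow space. There the Hamiltonian is $\nu\sum M_j+G+Z_0$, and it has the solution
\[
z_{[j,p]}(t)=\delta e^{i(\nu+\partial_jG)t-is}\eta_{[j,p]}(s),\qquad s=2\kappa_0\delta^2t .
\]
The numbers $\partial_jG\preceq\delta^2$ are constant in time. Put
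\[
\widetilde U=e^{i\vartheta}\big(\sqrt{1-\|\Psi z\|^2}\,e_\one+\Psi z\big),\qquad \dot\vartheta=\partial_MH_M(\Psi z)|_{M=1},
\]
and $U=\Pi_{|\xi|\le K}\widetilde U$. Since $\|z\|_\fA\preceq\delta$, the remainder in Lemma \ref{normal} and its derivative are $O(\delta^{R/2})=O(\rho^5)$. Since $\|\widetilde U\|_\fA\ls1$ and $K/P\ge P^{1/n}$, the difference $\widetilde U-U$ is negligible in $\ell^1$. This proves (i).

For (ii), first linearize at $\widetilde U$. On the complement of $\ell^2(\cR)$ the evolution is unitary, by Lemma \ref{sector}, and we solve with zero data. On $\ell^2(\cR)$ use the coordinates $(M,\vartheta,z)$ composed with $\Psi$. Their differential and its inverse are bounded on $\ell^2$ and on $\fA$. Up to an operator error $O(\rho^5)$, the linearized system is triangular. The variation of $M$ is the integral of its source. The variation of $z$ solves the linearization for $H^{(2)}+Z$, with a source which includes a bounded multiple of the variation of $M$. The variation of $\vartheta$ is then found by integration. We take zero data for $M$ and $\vartheta$.

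By Lemma \ref{normal}(a), the fast part of the variation of $z$ decouples and evolves unitarily, so we take zero data for it too. For the slow part, remove the phases $e^{i(\nu+\partial_jG)t}$, and let $z^{(j)}$ be the part of $z$ in direction $j$. We obtain the linearization for $Z_0$ with the additional term $i\sum_j\beta_j(v)z^{(j)}$, where
\[
\beta_j(v)=2\sum_{j'}\partial_j\partial_{j'}G\,\operatorname{Re}\langle v,z^{(j')}\rangle .
\]
The functions $iz^{(j)}$ solve the homogeneous linearization for $Z_0$, and every $\beta_{j'}$ vanishes on them. So if $v$ is the solution given by Lemma \ref{orbit}, then $v+i\sum_jz^{(j)}\int_0^t\beta_j(v)$ solves the slow equation.

Altogether we have found $r$, bounded by $\delta^{-C}\|f\|_{L^1L^2}$, with the same bound for $\|r(0)\|_\fA$. Subtract the negligible constant $\Pi_{|\xi|>K}r(0)$, replace $\widetilde U$ by $U$, and project to $|\xi|\le N$ using Lemma \ref{range}. The result solves the equation in (ii) with source $f+Ef$, where $E$ has norm $O(\delta^{-C}\rho^5)$ on $L^1L^2$. A Neumann series removes $E$.
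\end{proof}

\subsection*{The lens}
We compute the action of $\cA$ at high frequencies. Call $\xi$ \emph{high} if $|\xi_j|\ge10K$ for all $j\le d$.

\begin{lemma}\label{lens}
There is a real function $\beta(t)$ such that $\|\cA-\beta\|\preceq\delta^3$ on functions with high spectrum. If, in addition, $\xi_1,\dots,\xi_d$ are odd and at most $P^2/4$ in absolute value on the spectrum, then
\begin{equation}\label{lenseq}
\cA=\beta+c_*\delta^4\sum_{j\le d}\cos mx_j+\dot{\mathcal O}+O(\delta^4N^{-47}).
\end{equation}
Here $\mathcal O(t)$ has norm $\preceq\delta^2$, and moves frequencies by at most $4K$.
\end{lemma}
\begin{proof}
By Lemmas \ref{normal} and \ref{orbit} we can write $U=e^{i\vartheta}(e_\one+U_1+U_2+U_3)$, where
\begin{gather*}
U_1=\delta\sum_{j\le d}\sum_{p\in\mathcal P}e^{i(\nu+\partial_jG)t-is}\eta^0_{[j,p]}(s)\,e_{[j,p]},\\
U_2=\Psi_2(U_1)-\tfrac12\|U_1\|^2e_\one ,
\end{gather*}
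and $\|U_i\|_{\ell^1}\preceq\delta^i$. The coefficient of $e_\xi$ in $U_i$ is $e^{i\nu l_0(\xi)t}$ times a slowly varying function, with derivative $\preceq\delta^{i+2}$ in $\ell^1$. Expand $|U_\tau|^4$ into products of four basis functions. Products of total order at least five in $\delta$ go into the error.

Fix a product. Let $r_j$ be the number of its factors whose $j$th frequency is not $1$, and let $(h_j,\sigma_j)$ be as in \eqref{hop}. If $h_j\ne0$ and $|\sigma_j/h_j|\le6K$, then \eqref{hop} fails for high $\xi$. We deduce three rules for high $\xi$.
\begin{itemize}
\item If $r_j=1$, with frequency $p$, the product does not act. Indeed $|\sigma_j|=p^2-1\ne0$ and $|h_j|\ge p-3\ge p/2$.
\item If $r_j=0$, or if $r_j=2$ and the two factors have opposite conjugation, only $(h_j,\sigma_j)=(0,0)$ acts. Indeed, in the second case $\sigma_j=p^2-p'^2$, and $h_j$ differs from some $\pm p\pm p'$ by at most $2$.
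\item If $r_j=2$, and the two factors have the same conjugation and even frequencies, the product does not act. Indeed $h_j$ is even and $\sigma_j\equiv2\pmod4$.
\end{itemize}
A term with $(h_j,\sigma_j)=(0,0)$ for all $j$ is a scalar. We collect these scalars in $\beta$.

Consider a product of order at most four which contains $U_3$. Its other factors are copies of $e_\one$ and at most one $U_1$. By the rules it is a scalar, or does not act, unless it contains $U_1$ with the same conjugation as $U_3$. In that case it oscillates like $e^{il\nu t}$ with $l\ne0$.

In a product of order at most four without $U_3$, all frequencies other than $1$ lie in $\mathcal P$ and are even, and $\sum r_j\le4$. By the rules it is a scalar, or does not act, unless one $r_j$ is $3$ or $4$ and the others vanish. If $r_j=3$, the product has three factors $U_1$ and oscillates like $e^{\pm i\nu t}$.

The oscillating terms found so far have size $\preceq\delta^3$, and their amplitudes have derivative $\preceq\delta^5$. So they equal $\dot{\mathcal O}$ up to an error $\preceq\delta^5$, with $\mathcal O\preceq\delta^3$.

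There remain the products of four factors $U_1$ in one direction $j$. Let the frequencies be $p_1,p_3$ for the unconjugated factors and $p_2,p_4$ for the conjugated ones. If $k_{p_1}+k_{p_3}\ne k_{p_2}+k_{p_4}$, the product has size $\preceq\delta^4$ and oscillates at a frequency $\gtrsim\delta^2/Q$. Its primitive is $\preceq\delta^2$, and we add it to $\mathcal O$. Otherwise the product is constant in time, and there are two cases. If $\{p_1,p_3\}=\{p_2,p_4\}$, then $\sigma_j=0$, and only a scalar acts on high frequencies. In the other case the product consists of two different pairs, with opposite orientations. Let $m_1,m_2$ be the differences and $s_1,s_2$ the sums of these pairs. The dependence on $x_j$ and the value of $\sigma_j$ are
\[
(\cos m_1x_j-\cos s_1x_j)(\cos m_2x_j-\cos s_2x_j),\qquad \sigma_j=m_1s_1-m_2s_2 .
\]
We have $|\sigma_j/h_j|\ls P$ whenever $|h_j|\gtrsim P$. The same holds for $h_j=\pm(s_1-s_2)\ne0$, because $\sigma_j=m_1(s_1-s_2)+(m_1-m_2)s_2$. So, apart from scalars, only $h_j=\pm m$ acts, and it comes from one pair of each family.

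Let $\xi_j$ be odd, with $|\xi_j|\le P^2/4+m$. By \eqref{hop} and \eqref{digits}, exactly two such products move $\xi_j$ to $\xi_j+m$. One corresponds to $\xi=\xi_j$ in \eqref{digits}. The other is the conjugate of the product for $\xi=-\xi_j-m$. Each occurs four times in $|U_\tau|^4$, contains $e^{imx_j}$ with coefficient $1/4$, and gains a factor $\int\varphi_1^4=3/2$ from each other direction. So the matrix element of $\cA$ is
\[
2\cdot3\cdot4\cdot\tfrac14\cdot\big(\tfrac32\big)^{d-1}\delta^4\big(1+O(N^2/Q)\big)=\tfrac12c_*\delta^4\big(1+O(N^{-48})\big).
\]
The move from $\xi_j+m$ to $\xi_j$ is the adjoint. This proves \eqref{lenseq}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pump}(iii)]
Let $W_0(t)$ be the function
\[
e^{i\int_0^t\beta}\,e^{ix_n}\prod_{j\le d}f_{c_*\delta^4t}(x_j),
\]
truncated to $50K\le|\xi_j|\le P^2/4$ for $j\le d$. By Lemma \ref{profile} it solves
\[
\dot W_0=i\Big(\beta+c_*\delta^4\sum_j\cos mx_j\Big)W_0
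\]
up to a negligible error. Let $W$ solve $\dot W=i\cA W$ with $W(0)=\Pi_{|\xi|\le200K}W_0(0)$. By Lemma \ref{range}, $W$ has spectrum in $\{\xi_n=1,\ |\xi|\le N\}$, where $D\cN(U)=\cA$.

Put $W_1=W_0+i\mathcal OW_0$. The function $\mathcal OW_0$ has high spectrum, so $\|(\cA-\beta)\mathcal OW_0\|\preceq\delta^5$. Lemma \ref{lens} therefore gives $\|\dot W_1-i\cA W_1\|\ls\delta^4N^{-47}$. The evolution is unitary, $\|W_1-W_0\|\preceq\delta^2$, and $T_1\delta^4\ls P^3\le N^2$. Hence $\|W-W_0\|\ls N^{-45}$ on $[0,T_1]$. Since $c_*\delta^4T_1=\gamma$, this proves (iii).
\end{proof}

\section{Nonlinear estimates and the main result}\label{non}

\noindent
For $t\in I$ put
\[
\sU(t)=\eps U(\eps^4(t+T)),\qquad \sW(t)=\mu W(\eps^4(t+T)),
\]
and write $\tau=\tau(t)$. By Lemma \ref{typical}, for almost every $\theta$ and all large $P$,
\begin{equation}\label{sizes}
[\sU]_\infty\ls\eps,\qquad[\sW]_6\le N\mu .
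\end{equation}
We fix such a $\theta$, satisfying also \eqref{dioph}. We look for a solution of \eqref{int} in the form $a=\sU+\sW+r$. The equation for $r$ is
\begin{equation}\label{req}
\dot r=iD\cN_\tau(\sU)r+F_0+iF(\sW+r),
\end{equation}
where
\begin{align*}
F_0&=i\cN_\tau(\sU)-\dot\sU+i\big(D\cN_\tau(\sU)-D\cN(\sU)\big)\sW,\\
F(v)&=\cN_\tau(\sU+v)-\cN_\tau(\sU)-D\cN_\tau(\sU)v .
\end{align*}
Since $n\ge n_0$, we have
\begin{equation}\label{room}
\eps^4N^{17n/10}\le N^{-n/4}.
\end{equation}

\begin{lemma}\label{linear}
There is a real linear map $\mathcal G$, defined on functions $g\in Y$ with $g(-T)=0$, such that $r=\mathcal Gg$ satisfies
\[
r(t)=r(-T)+i\int_{-T}^tD\cN_\tau(\sU)r+g(t),\qquad\|r\|_Y\le\delta^{-C}\|g\|_Y ,
\]
and $r(-T)$ has spectrum in $|\xi|\le5K$.
\end{lemma}
\begin{proof}
Let $\Pi_>$ be the projection to $|\xi|>N^{6/5}$. With $\cA_\tau$ and $\cA$ now formed from $\sU$, write
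\[
D\cN_\tau(\sU)=\mathcal L+\mathcal E,\qquad\mathcal L=D\cN(\sU)+\Pi_>(\cA_\tau-\cA)\Pi_> .
\]
We first solve $\dot r=i\mathcal Lr+f$ for $f\in L^1\ell^2_w$. On $|\xi|\le N$ we use Proposition \ref{pump}(ii). On $|\xi|>N$ the operator $\mathcal L$ is self-adjoint, and we solve with zero data. The weight commutes with $\cA$, by Lemma \ref{range}. The operator $\cA_\tau$ moves frequencies by at most $4K$, and $w$ is constant for $N^{11/10}\le|\xi|\le\delta^{-6}$. Hence $\|[w,\mathcal L]w^{-1}\|\ls\eps^4K\delta^6$. The integral of this over $I$ is $O(1)$. So $\|r\|_{L^\infty\ell^2_w}\le\delta^{-C}\|f\|_{L^1\ell^2_w}$.

Each matrix element of $\mathcal E$ is a sum of terms with four coefficients of $\sU$ and a factor $e^{i\kappa\cdot\tau(t)}$, $\kappa\ne0$. For a term from $\cA_\tau$, the frequencies involved are $O(N^{6/5})$, so $|\kappa|\ls KN^{6/5}\le N^{17/10}$. For a term from $\cB_\tau$, either $|\kappa|\ls K^2$, or the frequencies are so large that $|\kappa\cdot\theta|\ge1$. In all cases \eqref{dioph} gives $|\kappa\cdot\theta|\gtrsim N^{-17n/10}$. Let $\mathcal Q$ be obtained from $\mathcal E$ by dividing each term by $\kappa\cdot\theta$. By \eqref{room} and Proposition \ref{pump}(i), on $\ell^2_w$,
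\[
\|\mathcal Q\|\ls N^{-n/4},\qquad\|\dot{\mathcal Q}-i\mathcal E\|\ls\eps^4N^{-n/4}.
\]
So $(1+\mathcal Q)r$ solves the equation with $D\cN_\tau(\sU)$ in place of $\mathcal L$, up to an error in the source of relative size $\delta^{-C}N^{-n/4}$. A Neumann series removes this error. The initial value has spectrum in $|\xi|\le5K$.

Finally, apply this with $f=iD\cN_\tau(\sU)g$, and add $g$ to the solution. Since $D\cN_\tau(\sU)$ has norm $O(\eps^4)$ on $\ell^2_w$ and $\eps^4|I|=T_1$, the bound in $Y$ follows from \eqref{elem}.
\end{proof}

\begin{lemma}\label{source}
We have $\|\int_{-T}^tF_0\|_Y\le\mu\rho$.
\end{lemma}
\begin{proof}
The spectrum of $F_0$ lies in $|\xi|\le2N$, where $w\ls1$. By Proposition \ref{pump}(i), the term $i\cN(\sU)-\dot\sU$ contributes $O(T_1\eps\rho^3)=O(T_1\mu\rho^2)$. The rest of $F_0$ is $O(T_1\eps)$ in $L^1L^2$. It consists of terms $e^{i\kappa\cdot\tau(t)}$ with $|\kappa\cdot\theta|\gtrsim N^{-17n/10}$, as in the previous proof. Integrate by parts in time, and note that $\|\widehat U\|_{\ell^1L^\infty}+\|\widehat W\|_{\ell^2L^\infty}\ls T_1$. By \eqref{room}, the primitive is $O(T_1^5\eps N^{-n/4})$ in $\ell^2L^\infty$. The second inequality in \eqref{elem} bounds it in $Y$ by $O(T_1^3\eps N^{-n/8})$. This is much smaller than $\mu\rho$ for $n\ge n_0$.
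\end{proof}

\begin{lemma}\label{multi}
On the ball $\|r\|_Y\le\mu\rho^{3/4}$, the map $r\mapsto\int_{-T}^tF(\sW+r)$ is bounded in $Y$ by $\delta^{-6}\mu\rho$, and has Lipschitz constant at most $\delta^{-6}\rho^{1/3}$.
\end{lemma}
\begin{proof}
Each term of $F(\sW+r)$ has $5-j$ factors $\sU$, and $j\in\{2,3,4,5\}$ factors $\sW$ or $r$. By \eqref{dual} we test it against $v$ with $\|v\|_{Y_{1/w}}\le1$. We place $\sU$ in $L^\infty$ and the other $j$ factors in $L^6$. We place $v$ in $L^2$ if $j\le3$, and in $L^6$ if $j\ge4$. Recall that $|I|\eps^4=T_1$ and $\mu=\rho\eps$.

If there is no factor $r$, we may restrict $v$ to $|\xi|\le5N$. By \eqref{sizes} and Lemma \ref{long}, the contribution is $\ls T_1N^5\mu\rho^{j-1}$ for $j\le3$, and $\ls T_1N^8\mu\rho^{j-1-2/3}$ for $j\ge4$. Both are $\ls\delta^{-5}\mu\rho$.

Otherwise, decompose each $r$ into dyadic pieces $r_L$ with $L\ge N$, where $r_N$ contains all $|\xi|\le N$. We regard $\sW$ as a piece of size $N$. Lemma \ref{long} and $w\ge(|\xi|/N)^{2n}$ give
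\[
[r_L]_6\ls N^3\rho^{-2/3}(N/L)^{3n/2}\|r\|_Y\le\mu(N/L)^{3n/2}.
\]
Single out a factor $r$ of largest frequency, and let $L$ be the largest size among the other $j-1$ factors. Summed over their sizes, those factors contribute $\ls(N\mu)^{j-1}(N/L)^{3n/2}$. Cut the distinguished factor and $v$ into cubes of side $L$. Each cube of the former meets $O(1)$ cubes of $v$, and $w$ on these is at most a constant times its value on the given cube. Apply Lemma \ref{long} on each cube, and then the Cauchy--Schwarz inequality. The contribution is bounded by a constant times
\begin{align*}
&T_1N^{5}\rho^{j-1-2/3}(N/L)^{n}\|r\|_Y&&\text{if }j\le3,\\
&T_1N^{10}\rho^{j-1-4/3}(N/L)^{n/2}\|r\|_Y&&\text{if }j\ge4 .
\end{align*}
Summing over $L$ gives $O(\delta^{-5}\rho^{1/3}\|r\|_Y)$. These estimates are multilinear in the factors $r$, so they also give the Lipschitz bound.
\end{proof}

It remains to show that the probe causes blow-up when it focuses.

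\begin{prop}\label{virial}
Let $u$ be a smooth solution of \eqref{quintic}, odd in $x_1,\dots,x_d$, with $u(0)=u_0+v_0$. Suppose that $u_0$ is odd in these variables, has spectrum in $|\xi|\le K$, and $\|u_0\|_{\ell^1}\ls\eps$. Suppose also that, for some $|\zeta|=1$,
\begin{equation}\label{close}
\Big\|v_0-\mu\zeta S(\tau(-t_1))\Big(e^{ix_n}\prod_{j\le d}f_\gamma(x_j)\Big)\Big\|_{H^1}\le\mu N^{-30}.
\end{equation}
If $P$ is large, then $u$ does not exist on the whole of $[0,1]$.
\end{prop}
\begin{proof}
Suppose that it does. We work on $\Omega=(0,\pi)^d\times\T$, and all norms are taken there. Put $X_j=x_j-\pi/2$. Let $g$ be a smooth free solution, odd in $x_1,\dots,x_d$, and let $v=u-g$. Then $iv_t+\Delta_\theta v=-|u|^4u$, and $u,v,g$ vanish on $\partial\Omega$. Define
\begin{gather*}
V=\int_\Omega\sum_{j\le d}\theta_j^{-1}X_j^2|v|^2,\qquad J=\operatorname{Im}\int_\Omega\bar v\sum_{j\le d}X_j\partial_jv,\\
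\mathsf e=\big(\|g\|_{W^{1,\infty}}+\|g_t\|_{L^\infty}\big)\int_\Omega|u|^5 .
\end{gather*}
Integration by parts gives $V'=4J+O(\mathsf e)$, $\frac d{dt}\|v\|^2=O(\mathsf e)$, and
\begin{gather*}
\frac d{dt}\Big(\sum_{j\le n}\theta_j\|\partial_jv\|^2-\frac13\|u\|_{L^6}^6\Big)=O(\mathsf e),\\
J'\le2\sum_{j\le d}\theta_j\|\partial_jv\|^2-\frac{2d}3\|u\|_{L^6}^6+O(\mathsf e).
\end{gather*}
In the last line we dropped the boundary terms $-\theta_j\int|X_j||\partial_jv|^2\le0$, taken over the faces $x_j\in\{0,\pi\}$. Integrating twice, we obtain for $0\le t\le1$
\begin{equation}\label{vir}
V(t)\le p(t)-\frac{8(d-1)}3\int_0^t(t-s)\|u(s)\|_{L^6}^6\,ds+O\Big(\int_0^t\mathsf e\Big),
\end{equation}
where
\[
p(t)=\sum_{j\le d}\theta_j^{-1}\|(X_j-2it\theta_j\partial_j)v(0)\|^2+4t^2\theta_n\|\partial_nv(0)\|^2 .
\]
First take $g=0$ and $t=1$. Since $V\ge0$, we get
\[
\int_0^{1/2}\|u\|_{L^6}^6\ls\|u(0)\|_{H^1}^2\ls(\eps N)^2 .
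\]
Now take $g=e^{it\Delta_\theta}u_0$, so that $v(0)=v_0$. By H\"older's inequality,
\[
\int_0^{1/2}\mathsf e\ls(\eps N)^{8/3}\le\mu^2N^{-10},
\]
because $n\ge n_0$. In particular $\|v(t)\|\approx\mu$ on $[0,t_1]$.

Let $\lambda=N^{1-2/n}$ and $h=(\lambda N)^{-1}$, and let $t_1-h\le t\le t_1$. By Lemma \ref{profile} and \eqref{close}, $v_0$ agrees on $\Omega$ with a unimodular multiple of $\mu e^{ix_n}\prod_j(e^{-it_1\theta_j\partial^2}b)(X_j)$, up to $O(\mu N^{-30})$ in $H^1$. On the line, \eqref{focus} gives
\[
\|(X-2it\theta_j\partial)e^{-it_1\theta_j\partial^2}b\|\le\|Xb\|+2\theta_jh\|b'\|\ls\lambda^{-1}.
\]
Hence $p(t)\ls\mu^2\lambda^{-2}$, and \eqref{vir} gives $V(t)\ls\mu^2\lambda^{-2}$. So half of the mass of $v(t)$ lies in a set of measure $O(\lambda^{-d})$. H\"older's inequality yields
\[
\|v(t)\|_{L^6}^6\gtrsim\mu^6\lambda^{2d}\ge\mu^6N^{2n-6}=\mu^2N^6 .
\]
The same bound holds for $u(t)$, since $\|g\|_{L^6}^6\ls\eps^6\le\mu^2$. Insert this into \eqref{vir} at $t=t_1$. With constants $c,c'>0$ independent of $P$,
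\[
0\le V(t_1)\le c'\mu^2\lambda^{-2}-ch^2\mu^2N^6=\mu^2\lambda^{-2}(c'-cN^4).
\]
This is impossible for large $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the map
\[
r\longmapsto\mathcal G\int_{-T}^t\big(F_0+iF(\sW+r)\big).
\]
By Lemmas \ref{linear}, \ref{source} and \ref{multi}, on the ball $\|r\|_Y\le\mu\rho^{3/4}$ it is bounded by $\delta^{-C}\mu\rho$ and has Lipschitz constant at most $\delta^{-C}\rho^{1/3}$. Since $\rho=\delta^{C_2}$ with $C_2$ large, it is a contraction of this ball. Its fixed point solves \eqref{req}. Hence
\[
u(t)=S(\tau(t))(\sU+\sW+r)(t)
\]
is a solution of \eqref{quintic} in $C(I;H^{2n})$.

The datum $\phi_N=u(-T)$ has spectrum in $|\xi|\le200K$, and $\|\phi_N\|\ls\eps$. So $u$ is smooth, and for every $s\ge0$,
\[
\|\phi_N\|_{H^s}\ls_s\eps K^s\le N^{(s-n+C_0)/2},\qquad C_0=2C_1C_2+6 .
\]
At the time $-t_1$, write $u=u_0+v_0$ with $u_0=S(\tau(-t_1))\sU(-t_1)$. Proposition \ref{pump}(iii), Lemma \ref{profile} and the bound $\|r\|_{H^1}\ls N\|r\|_Y\le N\mu\rho^{3/4}$ show that \eqref{close} holds. By Proposition \ref{virial}, the solution cannot be continued up to the time $1-t_1$. Its lifespan, counted from $-T$, is therefore at most $|I|+1<N^{2n}$. This holds for almost every $\theta$ and all large admissible $P$, which proves the theorem.
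\end{proof}

\end{document}
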